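\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\nz}[1]{\|#1\|_0}
\newcommand{\one}{\mathbf{1}}
\newcommand{\NP}{{\bf NP}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\rank}{rank}

\title{Optimal inapproximability of sparse generalized inverses\\
and of sparse solutions of linear systems}
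\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{generalized inverse} of a real matrix $A$ of rank $r$ is a matrix $H$
with $AHA=A$. Inverting any nonsingular $r\times r$ submatrix gives one whose
number of nonzeros is within a factor $r$ of the minimum. We prove that the
exponent in this guarantee is optimal: for every $\epsilon>0$, approximation
within $r^{1-\epsilon}$ is \NP-hard. The same threshold holds when any proper
subset of the other three Moore-Penrose properties is imposed, and for symmetric
and symmetric reflexive generalized inverses. In particular, we settle the two
complexity questions left open by Xu, Fampa, Lee and Ponte.

The underlying result concerns the basic problem of sparse optimization. Given $r$
rational linear equations in at most $r^{1+\epsilon}$ unknowns, it is \NP-hard to
tell whether some solution has at most $r^{\epsilon}$ nonzeros or every solution
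has at least $r$. Our main reduction is deterministic, does not use the PCP
theorem, and applies to homogeneous systems over every field. So it also gives
\NP-hardness within $N^{1-\epsilon}$ for the spark of a matrix with $N$ columns
and for the minimum distance of a linear code of length $N$, and within
$N^{1/2-\epsilon}$ for the Euclidean shortest-vector problem.
\end{abstract}

\noindent{\bf Key words.} generalized inverse; sparse optimization; hardness of
approximation; lossless expander

\smallskip
\noindent{\bf AMS subject classifications.} Primary: 68Q17, 90C26; secondary:
15A09, 90C60

\section{Introduction}\label{sec:intro}

When a least-squares or minimum-norm problem must be solved for one matrix $A$ and
many right-hand sides $b$, it pays to prepare a matrix $H$ for which $Hb$ is
always a solution. The Moore-Penrose (M-P) pseudoinverse $A^+$ is such a matrix,
but it is usually dense, and there are often much sparser choices.
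\cite{DG,FFL} proposed searching for them by linear optimization, and
\cite{FL18,XFLP} gave block constructions with guaranteed sparsity. Further
methods appear in \cite{PFLX,MFL,FL26}. All of these control a surrogate, such as
the 1-norm or the number of nonzero rows. We determine how well the number of
nonzeros itself can be approximated.

We write $\nz{\cdot}$ for the number of nonzeros of a vector, matrix or function,
$I$ for an identity matrix, $J$ for an all-ones matrix, and $e_j$ for a standard
unit vector. An average over a finite list is denoted by $\avg$, and logarithms
are to base 2. Input matrices are rational and nonzero, and all of our reductions
are deterministic and run in polynomial time.

The problems that we study come from the following characterization.

\begin{theorem}[see \cite{Penrose}]
Let $A\in\mathbb{R}^{m\times n}$. Exactly one $H\in\mathbb{R}^{n\times m}$, namely
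$H=A^+$, has all four of the properties
\begin{align}
&AHA=A, \tag{P1}\\
&HAH=H, \tag{P2}\\
&(AH)^\top=AH, \tag{P3}\\
&(HA)^\top=HA. \tag{P4}
\end{align}
\end{theorem}

A matrix with P1 is a \emph{generalized inverse}. In the terminology of
\cite{XFLP}, it is \emph{reflexive}, \emph{ah-symmetric} or \emph{ha-symmetric} if
it also has P2, P3 or P4, respectively. It is well known that P1+P3 is equivalent
to $AH=AA^+$, and that P1+P4 is equivalent to $HA=A^+A$. Minimizing $\nz{H}$
subject to P1 and a proper subset of the other properties gives seven problems,
\[
SGI1,\quad SGI12,\quad SGI13,\quad SGI14,\quad SGI123,\quad SGI124,\quad SGI134,
\]
where the digits list the properties imposed. For symmetric $A$, adding the
constraint $H^\top=H$ to the first two gives $symSGI1$ and $symSGI12$.
\cite{DG} showed that $SGI1$ is \NP-hard. \cite{XFLP} extended this to all of the
others except $SGI134$ and $symSGI12$, and posed those two as open problems.

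Approximation within a factor of the order of the rank is easy. The following
proposition collects consequences of the constructions and sparsity bounds of
\cite{FL18,XFLP,MFL}.

\begin{proposition}\label{prop:easy}
Let $r:=\rank(A)$. In polynomial time, $SGI134$ can be approximated within a
factor $2r$, and each of the other eight problems within a factor $r$.
\end{proposition}

\begin{proof}
Every generalized inverse has rank at least $r$, and so at least $r$ nonzeros.
Placing the inverse of a nonsingular $r\times r$ submatrix in the transposed
position, with zeros elsewhere, gives a reflexive generalized inverse with at most
$r^2$ nonzeros. For symmetric $A$, the submatrix can be taken to be principal.
This handles $SGI1$, $SGI12$ and the two symmetric problems.

Let $A$ have $m'$ nonzero rows and $n'$ nonzero columns. Then $AA^+$ has $m'$
nonzero columns, so P1+P3 forces $\nz{H}\ge m'$. Let $\hat A$ consist of $r$
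independent columns of $A$. Placing $(\hat A^\top\hat A)^{-1}\hat A^\top$ in the
corresponding rows of $H$ gives P1+P2+P3 \cite[Theorem 3.3]{XFLP}, with at most
$rm'$ nonzeros. Transposition handles $SGI14$ and $SGI124$.

For $SGI134$, the optimal value is at least $\max\{m',n'\}$. Restrict $H$ to the
$n'\times m'$ block that contains the nonzeros of $A^+$. The system $AH=AA^+$,
$HA=A^+A$ is then feasible and has rank at most $r(m'+n')$, so a basic solution
has at most that many nonzeros.
\end{proof}

These algorithms make no effort to choose well. Our main result is that no
efficient algorithm improves on their exponent.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$, each of the nine problems is \NP-hard to approximate
within a factor $r^{1-\epsilon}$, where $r:=\rank(A)$.
\end{theorem}

We obtain this from a sharper statement about matrices that are nearly square.

\begin{theorem}\label{thm:right}
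Fix $\epsilon>0$. Given a rational $r\times n$ matrix $A$ of rank $r$, with
$n\le r^{1+\epsilon}$, it is \NP-hard to distinguish between the following cases.
\begin{enumerate}[label=(\arabic*)]
\item $AH=I$ for a $0/1$ matrix $H$ with at most $r^{\epsilon}$ nonzeros in each
column.
\item Every $r$ columns of $[A~~I]$ are linearly independent. Consequently, every
solution of $Ax=e_j$ has at least $r$ nonzeros, and every generalized inverse of
$A$ has at least $r^2$.
\end{enumerate}
\end{theorem}

Looking at one column, we see that even when $r$ linear equations are promised to
have an $r^\epsilon$-sparse solution, it is \NP-hard to save a single nonzero over
the $r$ that Gaussian elimination provides.

Finding a sparsest solution of a real linear system, or a smallest dependent set
of columns, has long been known to be \NP-hard (see \cite{Natarajan,TP}). For $N$
unknowns, \cite{ABSS,AK} ruled out the factor $2^{\log^{1-\epsilon}N}$ for
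sparsest solutions, assuming that \NP{} has no quasi-polynomial-time algorithms.
We know of no earlier \NP-hardness result with a polynomial factor over
$\mathbb{Q}$ or $\mathbb{R}$. There is a parallel literature on codes and
lattices; see \cite{DMS,HR} for the homogeneous problems. \cite{DKRS} reached the
factor $N^{c/\log\log N}$ for the closest-vector problem. In 2026, \cite{OpenAI}
announced hardness within a small fixed power of $N$ for that problem and for
binary nearest codeword, by an algebraic reduction in characteristic two, which we
do not use. Our results have consequences for codes and lattices too
(Corollary~\ref{cor:other}). That area is moving quickly, and we claim no priority
for those consequences.

Our reduction encodes a truth assignment by a list of tables, each with a single
nonzero entry, and it requires the tables to have consistent marginals. Signed
combinations of assignments, and a recursion that repeatedly shrinks the dimension
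to a fixed power of itself, go back to \cite{DKRS}. Testing a matrix through its
rows and columns is also a standard device (see \cite{BS}). The difficulty is to
make the number of tables much \emph{smaller} than the sparsity up to which the
equations are sound. For this, we use the lossless expanders of \cite{GUV}, which
have a linear version (see \cite{Cheraghchi}). Such expanders are known to
determine a sparse vector from a few of its marginals (see \cite{BGIKS}). Our main
technical contribution is a converse, for a suitable system of marginals: every
sparse consistent family of tables \emph{is} the family of marginals of a sparse
vector.

In \S\ref{sec:glue}, we prove this gluing theorem. In \S\ref{sec:systems}, we use
it to reduce 3SAT to a homogeneous linear system. In \S\ref{sec:ginv}, we prove
Theorems~\ref{thm:right} and~\ref{thm:main}. We close with some questions in
\S\ref{sec:conc}.

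\section{Gluing results}\label{sec:glue}

In this section, $\K$ is an arbitrary field, $T\ge3$ is a fixed integer, and
$\delta:=1/T$. Constants hidden in $O(\cdot)$ depend only on $T$. None of the
constructions depends on $\K$.

\subsection{Tables and isolation}

Let $U$ be a finite-dimensional vector space over $\F_2$. We regard its elements
as linear forms, and we call the elements of the dual space $U^*$ \emph{points}. A
\emph{table} on $U$ is a function $\mu:U^*\to\K$. It is \emph{$t$-sparse} if
$\nz{\mu}\le t$. We write $\one_x$ for the table that is $1$ at the point $x$ and
$0$ elsewhere. The \emph{marginal} of $\mu$ on a subspace $M\subseteq U$ is the
table on $M$ given by
\[
\mu|_M(y):=\sum_{x\in U^*:\ x\text{ restricts to }y}\mu(x).
\]
Taking marginals is linear and transitive, and it does not increase $\nz{\cdot}$.

If $f$ is a linear map from $U^*$ to vectors or matrices over $\F_2$, then $[f]$
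denotes the subspace of $U$ spanned by the coordinates of $f$. We identify the
points of $[f]$ with the values taken by $f$, so that
$\mu|_{[f]}(y)=\sum_{f(x)=y}\mu(x)$. We abbreviate $[f]+[f']$ to $[f,f']$.

\begin{definition}
Let $\cM$ be a set of subspaces of $U$. A family $\nu=(\nu_M)_{M\in\cM}$ of tables
is \emph{consistent} if $\nu_M$ and $\nu_{M'}$ have the same marginal on
$M\cap M'$, for all $M,M'\in\cM$. A table $\mu$ on $U$ \emph{extends} $\nu$ if
$\mu|_M=\nu_M$ for all $M\in\cM$. The set $\cM$ is \emph{$t$-gluing} for $U$ if
every consistent family of $t$-sparse tables on $\cM$ is extended by a $2t$-sparse
table on $U$.
\end{definition}

A consistent family has a well-defined marginal $\nu_L$ on every subspace $L$ of a
member of $\cM$. Subtracting the marginals of a table on $U$ preserves
consistency.

\begin{definition}
A map $f$ \emph{isolates} an element $x$ of a set $P$ if no other element of $P$
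has the value $f(x)$. A list of maps $f_1,\dots,f_\Delta$ is \emph{$t$-isolating}
if, whenever $|P|\le t$, the average over $j$ of the number of elements of $P$ not
isolated by $f_j$ is at most $|P|/40$.
\end{definition}

An isolated point of the support cannot be cancelled. So, for a $t$-isolating list
of linear maps and a $t$-sparse table $\mu$, we have
\begin{equation}\label{eq:iso}
\nz{\mu}\le\beta\,\avg_j\,\nz{\mu|_{[f_j]}},\qquad\text{where }\beta:=40/39 .
\end{equation}
We get isolating lists from the following result.

\begin{theorem}[{\cite[Theorem 3.3]{GUV}}]\label{thm:GUV}
Let $Q\in\F_q[Y]$ be irreducible of degree $d$, and let $h,k$ be positive
integers. For $y\in\F_q$ and a polynomial $x\in\F_q[Y]$ of degree less than $d$,
let
\[
f_y(x):=\big((x^{h^i}\bmod Q)(y)\big)_{i=0}^{k-1}\in\F_q^k .
\]
Then $\sum_y|f_y(P)|\ge\big(q-(d-1)(h-1)k\big)|P|$ for every set $P$ of at most
$h^k$ such polynomials.
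\end{theorem}

\begin{lemma}\label{lem:hash}
Given positive integers $d$ and $a$, we can construct, in time $(da)^{O(1)}$, a
$2^a$-isolating list of $\Delta\le(320d^2a)^{T+1}$ linear maps on $\F_2^d$, each
having at most $(1+\delta)a+\log\Delta$ output bits. The list is also
$2^a$-isolating when its maps are applied componentwise to $\tau$-tuples of
vectors, for any $\tau\le d$.
\end{lemma}

\begin{proof}
Let $\lambda:=\lceil\log(160d^2a)\rceil$, $h:=2^{T\lambda}$,
$\Delta:=q:=2^{(T+1)\lambda}$ and $k:=\lceil a/(T\lambda)\rceil$. A polynomial $Q$
can be found deterministically in the stated time \cite{Shoup}. Regard $\F_2^d$ as
the polynomials of degree less than $d$ with $0/1$ coefficients. Because $h$ and
$q$ are powers of 2, the maps $f_y$ are $\F_2$-linear. They have
$k\log q\le(1+\delta)a+\log\Delta$ output bits. Also $h^k\ge2^a$, and
$dhk/q\le\gamma:=1/(160d)$. Hence $\avg_y|f_y(P)|\ge(1-\gamma)|P|$ for
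$|P|\le2^a$.

A map $f$ fails to isolate at most $2(|P|-|f(P)|)$ elements of $P$. So every
nonempty $P$ with $|P|\le 2^a$ has an element that is isolated for all but a
fraction $2\gamma$ of the $y$.

Now let $P$ be a nonempty set of at most $2^a$ tuples. Among the first components
that occur in $P$, choose such an element. Among the second components of the
tuples having this first component, choose such an element, and continue. Any
other tuple of $P$ differs from the chosen one at some first position, where its
component was one of the candidates. So the chosen tuple is isolated for all but a
fraction $2\tau\gamma\le1/80$ of the $y$. Removing it and applying induction gives
$\avg_y|f_y(P)|\ge\frac{79}{80}|P|$. Therefore, on average, at most $|P|/40$
tuples are not isolated.
\end{proof}

For the rest of the section, all spaces are subspaces of $\F_2^D$, where $D\ge2$.
We let $\omega\ge c\log D$ be a multiple of $T$, where $c\ge T$ is a sufficiently
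large constant depending only on $T$, and we put
\[
r:=2^\omega,\qquad v:=(1+2\delta)\omega,\qquad w:=(1+3\delta)\omega\le2\omega .
\]
We apply Lemma~\ref{lem:hash} only with $d\le D$ and $a=\omega+3+2g$, where
$0\le 2g\le d$. For large $c$, we then have
\begin{equation}\label{eq:Delta}
\omega\ge16,\qquad\Delta\le(d\omega)^{O(1)},\qquad\log\Delta\le\delta\omega-9 .
\end{equation}
So the resulting list is $(8r\cdot2^{2g})$-isolating, and its maps have at most
$v-3+3g$ output bits.

For each space $U$, take coordinates from its reduced echelon basis, apply the
lemma with $d=\dim U$ and $g=0$, and let $\cS(U)$ be the set of subspaces $[f_j]$.
(Let $\cS(\{0\}):=\{\{0\}\}$.) These subspaces have dimension at most $v-3$. By
\eqref{eq:iso},
\begin{equation}\label{eq:sketch}
\nz{\mu}\le\beta\max_{S\in\cS(U)}\nz{\mu|_S}
\qquad\text{for every $8r$-sparse table $\mu$ on $U$.}
\end{equation}
In particular, two $4r$-sparse tables with the same marginals on $\cS(U)$ are
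equal.

\subsection{Reducing the dimension by a constant factor}

Our first construction works all the way down to dimension $w$. It rests on a
simple geometric fact: three affine subspaces that meet pairwise, and whose
direction spaces are independent, have a common point.

\begin{lemma}\label{lem:factor}
Let $d:=\dim U>w$, and let $\cL$ be a set of subspaces of $U$ of dimension at most
$v$. We can construct a $2r$-gluing set $\cM$ for $U$, with
$|\cM|\le|\cL|+(d\omega)^{O(1)}$, whose members have dimension at most
$(1-\delta/16)d$, and such that each $L\in\cL$ is contained in a member.
\end{lemma}

\begin{proof}
Let $g:=\lfloor\delta d/8\rfloor\ge\delta d/16$. Because $d>w$, we have
$d-v\ge\delta d/(1+3\delta)\ge4g$. So Lemma~\ref{lem:hash}, with
$a=\omega+3+2g$, gives maps $f_1,\dots,f_\Delta$ on $U^*$ with at most $d-g$
output bits. Choose a $g$-dimensional subspace $K_j$ of the kernel of $f_j$, and
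let $M_j\subseteq U$ be its annihilator. The points of $M_j$ are the cosets of
$K_j$ in $U^*$. Let $\cM$ consist of $M_1,\dots,M_\Delta$ and, for each $L\in\cL$,
a subspace $L^+\supseteq L$ of $U$ of dimension $d-g$.

Let $K\subseteq U^*$ be a subspace of dimension at most $2g$, and let $P$ be a set
of at most $8r$ cosets of $K$. Call $u\in P$ \emph{$j$-isolated} if $u+K_j$
contains no other member of $P$. We have:
\begin{enumerate}[label=(\roman*)]
\item on average over $j$, at most $|P|/40$ members of $P$ are not $j$-isolated;
\item $K\cap K_j\ne\{0\}$ for at most a fraction $1/40$ of the $j$.
\end{enumerate}
Indeed, if $u$ is not $j$-isolated, then $f_j$ isolates no point of $u$ in the
union of the cosets in $P$. That union has at most $2^a$ points, which gives (i).
If $K\cap K_j\neq\{0\}$, then $f_j$ isolates no point of $K$, which gives (ii).

Write $\nu_j$ for $\nu_{M_j}$. Consistency says that $\nu_i$ and $\nu_j$ have the
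same sum over each coset of $K_i+K_j$.

\smallskip
\noindent\emph{Claim. If $\nu_1,\dots,\nu_\Delta$ are consistent, $6r$-sparse and
not all zero, then there are $x\in U^*$ and $\theta\ne0$ with
$\nu_l(x+K_l)=\theta$ for at least $4\Delta/5$ indices $l$.}
\smallskip

Let $P_j$ be the support of $\nu_j$. Fix $i$ for which $N:=|P_i|$ is largest. If
$u\in P_i$ is $j$-isolated, then $\nu_j$ has sum $\nu_i(u)\ne0$ over $u+K_j$, so
$u+K_j$ contains a member of $P_j$. We say that $(u,j)$ is \emph{matched} if $u$
is $j$-isolated and this member is unique. We then denote the member by $u_j$, and
we note that $\nu_j(u_j)=\nu_i(u)$.

For fixed $j$, the sets $u+K_j$ with $u$ $j$-isolated are disjoint. Suppose that
there are $N-z$ of them. Because $|P_j|\le N$, at most $z$ of them contain two or
more members of $P_j$. So at most $2z$ pairs $(u,j)$ are unmatched. The
disjointness also shows that $u\mapsto u_j$ and $u\mapsto u+K_j$ are injective on
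matched $u$.

Choose $u\in P_i$ and indices $j,l$ uniformly and independently, and consider four
bad events.
\begin{enumerate}[label=(\alph*)]
\item $(u,j)$ or $(u,l)$ is unmatched. By (i), this has probability at most $4/40$.
\item $(u,j)$ is matched, but $u_j$ is not $l$-isolated in $P_j$. Fixing $j$ and
using (i), this has probability at most $1/40$.
\item $(u,l)$ is matched, but $u+K_l=u_l+K_i$ is not $j$-isolated in the set
$\{y+K_i:y\in P_l\}$ of cosets of $K_i+K_l$. Fixing $l$ and using (i), this has
probability at most $1/40$.
\item The sum $K_i+K_j+K_l$ is not direct. By (ii), applied twice, this has
probability at most $2/40$.
\end{enumerate}
Suppose that none of these occurs. Because (b) fails, $u_j+K_l$ contains some
$y\in P_l$. Then $y+K_i\subseteq(u+K_l)+K_j$. Because (c) fails, $y+K_i=u+K_l$,
and so $y=u_l$. Cosets of two subspaces that lie in one coset of their sum must
intersect. Hence $u$, $u_j$ and $u_l$ intersect pairwise. Take $x\in u\cap u_j$,
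$x'\in u_j\cap u_l$ and $x''\in u_l\cap u$. The three terms of
\[
(x-x')+(x'-x'')+(x''-x)=0
\]
lie in $K_j$, $K_l$ and $K_i$. Because (d) fails, they all vanish. Therefore
$x\in u_l$, that is, $\nu_l(x+K_l)=\nu_i(u)$. Moreover, $x$ is the only point of
$u\cap u_j$, so it does not depend on $l$. The bad events have total probability
at most $1/5$, so some pair $(u,j)$ avoids them for at least $4\Delta/5$ indices
$l$. This proves the claim.

Now let $\nu$ be a consistent family of $2r$-sparse tables on $\cM$. While some
$\nu_j$ is nonzero, apply the claim and subtract the marginals of $\theta\one_x$
from the family. Each step decreases $\sum_j\nz{\nu_j}$, which is initially at
most $2r\Delta$, by at least $4\Delta/5-\Delta/5$. So there are at most $4r$
steps. Each step adds at most one nonzero to a table, so all tables remain
$6r$-sparse, as the claim requires.

At the end, every $\nu_j$ is zero. If the remaining table on some $L^+$ were
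nonzero, then by (i), some coset in its support would be $j$-isolated for some
$j$. Its marginal on $L^+\cap M_j$ would be nonzero, contradicting consistency.
Thus the sum of the subtracted tables is a $4r$-sparse extension of the original
family.
\end{proof}

\subsection{Reducing the dimension to a power}

Iterating Lemma~\ref{lem:factor} alone would take about $\log D$ rounds and give a
reduction of quasi-polynomial size. Our second construction is much faster in high
dimension.

\begin{lemma}\label{lem:power}
Let $d:=\dim U\ge\omega^8$, and let $\cL$ be a nonempty set of subspaces of $U$ of
dimension at most $v$. We can construct a $2r$-gluing set $\cM$ for $U$, with
$|\cM|\le|\cL|(d\omega)^{O(1)}$, whose members have dimension at most $d^{3/4}$,
and such that each $L\in\cL$ is contained in a member.
\end{lemma}

\begin{proof}
Let $s:=\lceil\sqrt d\,\rceil\ge2v$. Arrange the coordinates of a point
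$x\in U^*$, padded with zeros, as an $s\times s$ matrix $X_0=X_0(x)$ with rows
$x_1,\dots,x_s$. Lemma~\ref{lem:hash}, with $g=0$, gives $v\times s$ matrices
$E_j$ and $(s+v)\times v$ matrices $G_p$ such that
\begin{itemize}
\item the maps $Y\mapsto E_jY$ are $8r$-isolating on matrices with at most $s$
columns;
\item the maps $Y\mapsto YG_p$ are $8r$-isolating on matrices with at most $2v$
rows.
\end{itemize}

First consider a single $L\in\cL$. It is spanned by the coordinates of
$\sum_ix_iL_i$, for some $s\times v$ matrices $L_i$. Let $X=X(x)$ be the
$s\times(s+v)$ matrix whose $i$th row is
\[
\Big(x_i,\ \sum_{l\le i}x_lL_l\Big).
\]
Let $R_i$ be the matrix that selects rows $i-1$ and $i$ (only row 1, if $i=1$).
The image of $x\mapsto X(x)$ is described by the padding zeros and by a recurrence
between consecutive rows. Therefore,
\begin{equation}\label{eq:image}
\text{$Y$ is a value of $X$ if $R_iY$ is a value of $R_iX$ for every $i$.}
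\end{equation}
Let $\cR$ consist of all of the $E_j$ and all of the $R_i$, and let $\cM_L$
consist of the subspaces
\[
[E_jX,\,RX]\quad(\text{all $j$ and all $R\in\cR$}),\qquad\quad
[E_jX,\,XG_p]\quad(\text{all $j$ and $p$}).
\]
There are $(d\omega)^{O(1)}$ of them, each of dimension at most
$2v(s+v)\le12\omega\sqrt d\le d^{3/4}$. Also $L\subseteq[R_sX]$. We show that
$\cM_L$ is $2r$-gluing.

Let $\nu$ be a consistent family of $6r$-sparse tables on $\cM_L$. Write $N(f)$
for $\nz{\nu_{[f]}}$, and let $N:=\max_jN(E_jX)$. By \eqref{eq:iso}, we have
$N(XG_p)\le\beta\avg_jN(E_jXG_p)\le\beta N$ for every $p$. Applying
\eqref{eq:iso} again, now on the right, we get for all $j$ and $R$ that
\begin{equation}\label{eq:pairs}
N(E_jX,RX)\le\beta\,\avg_pN(E_jXG_p,RXG_p)\le\beta\max_pN(XG_p)\le\beta^2N .
\end{equation}

Fix $j$ and a value $u$ of $E_jX$. The \emph{slice at $u$} of a table on
$[E_jX,f]$ is its restriction to the entries with $E_jX=u$. Let $a(u,R)$ and
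$b(u,p)$ be the numbers of nonzeros in the slices at $u$ of $\nu_{[E_jX,RX]}$ and
$\nu_{[E_jX,XG_p]}$, respectively. The slice at $u$ of $\nu_{[E_jX,RXG_p]}$ is a
marginal of both. So \eqref{eq:iso} gives
\begin{equation}\label{eq:slices}
a(u,R)\le\beta\,\avg_pb(u,p),\qquad
b(u,p)\le\beta\,\bar a(u),\qquad\text{where }\bar a(u):=\avg_ia(u,E_i).
\end{equation}
If $N=0$, then \eqref{eq:pairs} and \eqref{eq:slices} show that all of the tables
vanish.

Suppose that $N>0$, and fix $j$ with $N(E_jX)=N$. For each of the $N$ values $u$
with $\theta_u:=\nu_{[E_jX]}(u)\ne0$, every slice at $u$ has sum $\theta_u$, so
$\bar a(u)\ge1$. Call such a $u$ \emph{good} if $\bar a(u)\le3/2$. By
\eqref{eq:pairs}, $\sum_u\bar a(u)\le\beta^2N\le1.06N$. Hence at least $0.88N$
values are good.

Let $u$ be good. By \eqref{eq:slices} and $3\beta^2/2<2$, each slice at $u$ has
exactly one nonzero, which equals $\theta_u$. Let it occur at the value $\rho_R$
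of $RX$, respectively at the value $\gamma_p$ of $XG_p$. Consistency on
$[E_jX,RXG_p]$ gives
\[
\rho_RG_p=R\gamma_p\qquad\text{for all $R$ and $p$.}
\]
Let $Y$ be the matrix whose $i$th row is the last row of $\rho_{R_i}$. Then
$YG_p=\gamma_p$, and so $(\rho_R-RY)G_p=0$ for all $R$ and $p$. An isolating list
separates any two elements, so $\rho_R=RY$ for all $R$. By \eqref{eq:image},
$Y=X(x_u)$ for some point $x_u$. Finally, $(u,\rho_{E_j})$ is a value of
$(E_jX,E_jX)$, so $E_jY=u$.

Subtract from $\nu$ the marginals of $\sum_{u\text{ good}}\theta_u\one_{x_u}$. In
the table on $[E_jX,E_iX]$, this erases the slices at good values and changes
nothing else. By \eqref{eq:pairs}, at most $1.06N-0.88N\le N/2$ nonzeros remain.
This holds for every $i$, so $N$ has been at least halved, by subtracting at most
$N$ point masses.

Starting from $2r$-sparse tables, we repeat until $N=0$. In all, we subtract at
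most $2r+r+\cdots\le4r$ point masses. So the tables remain $6r$-sparse throughout,
and we obtain a $4r$-sparse extension. Thus $\cM_L$ is $2r$-gluing.

Finally, let $\cM:=\bigcup_{L\in\cL}\cM_L$. A consistent family of $2r$-sparse
tables on $\cM$ has a $4r$-sparse extension $\mu_L$ on each $\cM_L$. For every
$j$, the subspace $[E_jX_0]$ lies in a member of every $\cM_L$, so all of the
$\mu_L$ have the same marginal on it. The maps $x\mapsto E_jX_0(x)$ are
$8r$-isolating, so the $\mu_L$ are equal, by \eqref{eq:iso}.
\end{proof}

\subsection{The recursion}

A table on a space of dimension $d$ has $2^d$ entries, so we can write down only
tables of dimension $O(\omega)$. We now combine the two lemmas so that the larger
tables exist only in the analysis.

\begin{theorem}\label{thm:glue}
Let $U\subseteq\F_2^D$, and let $\cL$ be a nonempty set of subspaces of $U$ of
dimension at most $v$. In time polynomial in $r$ and $|\cL|$, we can construct an
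$r$-gluing set $\cF\supseteq\cL$ for $U$, with $|\cF|\le r^\delta|\cL|$, whose
members have dimension at most $w$.
\end{theorem}

\begin{proof}
For a single subspace $L$ of dimension at most $v$, we construct an $r$-gluing set
$\cF(U,L)\supseteq\cS(U)\cup\{L\}$, by induction on $d:=\dim U$. Then
\[
\cF(U,\cL):=\bigcup_{L\in\cL}\cF(U,L)
\]
is also $r$-gluing. Indeed, the $2r$-sparse extensions obtained for the different
$L$ have the same marginals on $\cS(U)$, so they are equal, by \eqref{eq:sketch}.

If $d\le w$, we take $\cF(U,L):=\cS(U)\cup\{L,U\}$. Otherwise, we obtain $\cM$ by
applying Lemma~\ref{lem:factor} (if $d<\omega^8$) or Lemma~\ref{lem:power} (if
$d\ge\omega^8$) to the set $\cS(U)\cup\{L\}$. For $M\in\cM$, let
\[
\cL_M:=\big\{L'\in\cS(U)\cup\{L\}:L'\subseteq M\big\}\ \cup
\bigcup_{M'\in\cM}\cS(M\cap M'),
\]
and define $\cF(U,L):=\bigcup_{M\in\cM}\cF(M,\cL_M)$. This contains
$\cS(U)\cup\{L\}$.

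Let $\nu$ be a consistent family of $r$-sparse tables on $\cF(U,L)$. By induction,
its restriction to $\cF(M,\cL_M)$ is extended by a $2r$-sparse table $\mu_M$ on
$M$. For $S\in\cS(M\cap M')$, both $\mu_M$ and $\mu_{M'}$ have marginal $\nu_S$ on
$S$. By \eqref{eq:sketch}, they have the same marginal on $M\cap M'$. So
$(\mu_M)_{M\in\cM}$ is consistent. Because $\cM$ is $2r$-gluing, this family is
extended by a $4r$-sparse table $\mu$ on $U$, and then $\mu$ extends $\nu$. The
marginals of $\mu$ on $\cS(U)$ are tables of $\nu$, so they are $r$-sparse. By
\eqref{eq:sketch}, $\nz{\mu}\le\beta r\le2r$. This completes the induction.

It remains to bound the size. A call in dimension $d$ makes
$\sum_M|\cL_M|\le(d\omega)^{O(1)}$ recursive calls. Follow any branch of the
recursion. While $d\ge\omega^8$, the branching factor is $d^{O(1)}$, and $\log d$
shrinks by a factor of $3/4$ at each step. So the product of these branching
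factors is $D^{O(1)}$. After that, there are $O(\log\omega)$ further steps, each
with branching factor $\omega^{O(1)}$. A leaf contributes $\omega^{O(1)}$
subspaces. Therefore
\[
|\cF(U,L)|\le D^{O(1)}\,2^{O(\log^2\omega)}.
\]
The hidden constants do not depend on $c$, and $\omega\ge c\log D\ge c$. So the
bound is at most $2^{\delta\omega}=r^\delta$ when $c$ is large. The same estimate
bounds the number of calls. Each call uses only Lemma~\ref{lem:hash} and linear
algebra over $\F_2$, and takes time $(D\omega)^{O(1)}$.
\end{proof}

\section{Linear-system results}\label{sec:systems}

Consistency is a system of homogeneous linear equations in the entries of the
tables. Adding the clauses of a formula to it gives our basic reduction.

\begin{theorem}\label{thm:system}
For every $\epsilon>0$, there is a polynomial-time algorithm that maps a 3CNF
formula $\varphi$ to an integer $r$, at least the size of $\varphi$, and a matrix
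$B$ with entries in $\{0,\pm1\}$ and $N$ columns, where
$r\le N\le r^{1+\epsilon}$, such that the following hold.
\begin{enumerate}[label=(\arabic*)]
\item If $\varphi$ is satisfiable, then for each $j\le r$ there is a
$z\in\{0,1\}^N$ with $Bz=0$, $\nz{z}\le r^\epsilon$ and
$(z_1,\dots,z_r)^\top=e_j$.
\item If $\varphi$ is unsatisfiable, then, over every field, every nonzero
solution of $Bz=0$ has more than $r$ nonzeros.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $T\ge3$ with $6\delta\le\epsilon$, and let $c$ be as in \S\ref{sec:glue}. By
adding unused variables, we may assume that $\varphi$ has $\ell$ variables, where
$\ell$ exceeds the original size of $\varphi$, the number of clauses, and any given
constant. Let $\omega$ be the least multiple of $T$ that is at least
$c\log(2\ell)$. Then $r:=2^\omega$ is polynomial in $\ell$, and
$2\ell\le r^\delta$.

Let $D:=\ell+\omega\le2\ell$ and $U:=\F_2^D$. We view a point of $U^*$ as a truth
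assignment followed by $\omega$ free bits. Let $Z\subseteq U$ be spanned by the
coordinates of the free bits. For a clause $C$, let $U_C$ be spanned by the
coordinates of its variables. Put
\[
\cL:=\{Z\}\cup\{S+U_C:\ S\in\cS(U),\ C\text{ a clause of }\varphi\}.
\]
These subspaces have dimension at most $v$, and $|\cL|\le r^{2\delta}$, by
\eqref{eq:Delta}. Let $\cF$ be given by Theorem~\ref{thm:glue}, so that
$|\cF|\le r^{3\delta}$.

The unknowns are the entries of tables $\nu_F$, for $F\in\cF$, with the $r$
entries of $\nu_Z$ listed first. Their number satisfies
$r\le N\le r^{3\delta}2^w=r^{1+6\delta}$. The rows of $B$ express two
requirements:
\begin{itemize}
\item the family $(\nu_F)_{F\in\cF}$ is consistent;
\item for all $S$ and $C$, the table $\nu_{S+U_C}$ vanishes at each point that
falsifies $C$.
\end{itemize}
These are polynomially many equations, with coefficients in $\{0,\pm1\}$.

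If $\varphi$ is satisfiable, let $x$ be a satisfying assignment followed by any
choice of the free bits. The marginals of $\one_x$ form a $0/1$ solution with
$|\cF|\le r^\epsilon$ nonzeros. The free bits determine which entry of $\nu_Z$
equals 1. This proves (1).

For (2), suppose that there is a nonzero solution $\nu$, over some field, with at
most $r$ nonzeros. Because $\cF$ is $r$-gluing, $\nu$ is extended by a $2r$-sparse
table $\mu$ on $U$, and $\mu\ne0$. By the isolating property, there are
$S\in\cS(U)$ and a point $x$ in the support of $\mu$ such that no other point in
the support has the same restriction to $S$. For every clause $C$, the entry of
$\nu_{S+U_C}$ at the restriction of $x$ is then $\mu(x)\ne0$. So $x$ satisfies
every clause.
\end{proof}

\begin{corollary}\label{cor:other}
For every $\epsilon>0$, the following are \NP-hard.
\begin{enumerate}[label=(\arabic*)]
\item Over any fixed field, and for a $\{0,\pm1\}$ matrix $B$ with $N$ columns,
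approximating $\min\{\nz{z}:Bz=0,\ z\ne0\}$ within $N^{1-\epsilon}$. (This is the
spark of $B$, or the minimum distance of a linear code.)
\item In the same setting, approximating $\min\{\nz{z}:Bz=b\}$ within
$N^{1-\epsilon}$.
\item For fixed $1\le p<\infty$, approximating the least $p$-norm of a nonzero
vector in a lattice contained in $\mathbb{Z}^N$ within $N^{1/p-\epsilon}$.
\end{enumerate}
\end{corollary}

\begin{proof}
With parameter $\epsilon'<1$, the gap in Theorem~\ref{thm:system} exceeds
$r^{1-\epsilon'}\ge N^{1-2\epsilon'}$. This gives (1). For (2), append the equation
$z_1=1$. For (3), use the lattice $\{z\in\mathbb{Z}^N:Bz=0\}$, a basis of which can
be computed in polynomial time. An integer vector has $p$-norm at least
$\nz{z}^{1/p}$, with equality for $0/1$ vectors. In each part, an instance with no
feasible vector is recognized by Gaussian elimination, and it comes from an
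unsatisfiable formula.
\end{proof}

\begin{remark}
The exponent in (1) and (2) is optimal, because any feasible vector is an
$N$-approximation. For $p=2$, the exponent in (3) is optimal unless
$\NP={\bf coNP}$, because the gap problem with a suitable factor $O(\sqrt N)$ lies
in ${\bf coNP}$ \cite{AR}.
\end{remark}

\section{Generalized-inverse results}\label{sec:ginv}

To pass to generalized inverses, we compress the system of
Theorem~\ref{thm:system} to exactly $r$ equations. We use the rank-preserving
matrices of \cite{GR}, evaluated at one large integer.

\begin{lemma}\label{lem:compress}
Let $G$ be a $\{0,\pm1\}$ matrix with $p$ rows, let $\theta:=(pr)^r+1$, and let
$\Phi$ be the $r\times p$ matrix with $\Phi_{ij}:=\theta^{ij}$. If $r$ columns of
$G$ are linearly independent over $\mathbb{R}$, then so are the corresponding
columns of $\Phi G$.
\end{lemma}

\begin{proof}
Let $G'$ consist of these columns, and regard $\theta$ as an indeterminate. By the
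Cauchy-Binet formula,
\[
\det(\Phi G')=\sum_{S=\{j_1<\dots<j_r\}}\det(\Phi[:,S])\,\det(G'[S,:]).
\]
By the rearrangement inequality, $\det(\Phi[:,S])$ is monic of degree
$\sum_ii\,j_i$. Among the sets $S$ that index a row basis of $G'$, the one chosen
greedily from the last row upward dominates every other one componentwise. So its
term has strictly the largest degree, and $\det(\Phi G')$ is a nonzero integer
polynomial. Its coefficients have absolute value at most
$\binom pr(r!)^2\le(pr)^r$. A nonzero integer root divides the lowest nonzero
coefficient, so $(pr)^r+1$ is not a root.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:right}]
Take $B$, $r$ and $n:=N$ from Theorem~\ref{thm:system}. Let $\Pi:=[I_r~~0]$ select
the first $r$ of the $n$ coordinates, and let
\[
G:=\begin{bmatrix}B&0\\ \Pi&I_r\end{bmatrix}.
\]
With $\Phi$ as in Lemma~\ref{lem:compress}, write $\Phi G=[A_0~~C]$, where $C$ is
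$r\times r$. The last $r$ columns of $G$ are independent, so $C$ is nonsingular.
Define $A:=C^{-1}A_0$. Then $[A~~I]=C^{-1}\Phi G$, and $A$ can be computed in
polynomial time.

Suppose that $\varphi$ is satisfiable. The $j$th solution $z$ of
Theorem~\ref{thm:system}, part (1), satisfies
$G\binom{z}{-e_j}=0$, and so $Az=e_j$. These solutions are the columns of the
required right inverse. In particular, $\rank(A)=r$.

Suppose that $\varphi$ is unsatisfiable. A nonzero vector in the kernel of $G$ has
the form $\binom{z}{-\Pi z}$, with $z\ne0$ and $Bz=0$, so it has more than $r$
nonzeros. Hence every $r$ columns of $G$ are independent. By
Lemma~\ref{lem:compress}, the same holds for $[A~~I]$. Because $n\ge r$, we have
$\rank(A)=r$, and so P1 is equivalent to $AH=I$. A solution of $Ax=e_j$ with fewer
than $r$ nonzeros would give a dependency among at most $r$ columns of $[A~~I]$.
So every column of $H$ has at least $r$ nonzeros.
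\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\epsilon<1$. Let $A$ be an $r\times n$ instance from
Theorem~\ref{thm:right}, with parameter $\epsilon/2$, and let
$k:=r^{\epsilon/2}$. In case (1), let $Z$ be the sparse right inverse, so that
$\nz{Z}\le rk$. For each problem, we give a matrix of rank at most $2r$ whose
optimal values in the two cases differ by a factor of at least $r/(k+1)$. This
exceeds $(2r)^{1-\epsilon}$ for large $r$, which suffices.

\smallskip
\noindent\emph{$SGI1$, $SGI12$, $SGI13$ and $SGI123$.} As observed in \cite{XFLP},
for a matrix of full row rank, each of these has feasible set $\{H:AH=I\}$. So the
optimal value for $A$ is at most $rk$ in case (1), and at least $r^2$ in case (2).

\smallskip
\noindent\emph{$SGI14$ and $SGI124$.} Use $A^\top$.

\smallskip
\noindent\emph{$symSGI1$ and $symSGI12$.} We use the symmetric embedding of
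\cite{XFLP}. Let
\[
\bar A:=\begin{bmatrix}0&A\\A^\top&0\end{bmatrix},\qquad
\bar H:=\begin{bmatrix}0&Z^\top\\Z&0\end{bmatrix}.
\]
Then $\bar A$ has rank $2r$. In case (1), $AZA=A$ and $ZAZ=Z$, so $\bar H$ is a
symmetric reflexive generalized inverse of $\bar A$ with at most $2rk$ nonzeros.
For any symmetric generalized inverse of $\bar A$, the upper-right block of P1
says that its lower-left block is a generalized inverse of $A$. So in case (2), it
has at least $2r^2$ nonzeros.

\smallskip
\noindent\emph{$SGI134$.} Let $\hat A$ consist of $n$ copies of $A$, stacked
vertically. It has rank $r$, and
\[
\hat A^+=\tfrac1n[A^+~\cdots~A^+],\qquad
\hat A\hat A^+=\tfrac1nJ\otimes I_r,\qquad \hat A^+\hat A=A^+A .
\]
Write $H=[H_1~\cdots~H_n]$, with blocks of size $n\times r$. Then P1+P3+P4 for
$\hat A$ is equivalent to
\[
AH_l=\tfrac1nI\quad(l=1,\dots,n),\qquad\Big(\sum_lH_l\Big)A=A^+A .
\]
In case (2), each $H_l$ has at least $r^2$ nonzeros, so $\nz{H}\ge nr^2$. In case
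(1), let $H_l:=\frac1nZ$ for $l<n$, and let $H_n:=A^+-\frac{n-1}{n}Z$. This
satisfies both conditions, and $\nz{H}\le(n-1)rk+nr\le nr(k+1)$.
\end{proof}

\begin{remark}
For $SGI123$, the two cases are as far apart as one could ask. In case (1), there
is an ah-symmetric reflexive generalized inverse that is sparse and has all of its
entries in $\{0,1\}$. Yet, unless ${\bf P}=\NP$, no polynomial-time algorithm can
always find a generalized inverse of such a matrix with fewer than the $r^2$
nonzeros of an arbitrary block solution, however large its entries are allowed to
be.
\end{remark}

\section{Conclusions and open questions}\label{sec:conc}

All nine sparsity problems for generalized inverses can be approximated within
$O(r)$, and none within $r^{1-\epsilon}$ unless ${\bf P}=\NP$. In particular, the
block solutions of \cite{FL18,XFLP} are essentially optimal among efficient
methods in their worst-case guarantee on the number of nonzeros. Their local
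searches control the 1-norm at no cost to that guarantee. The obstruction is
already present for a single system of linear equations.

Several questions remain. Our bounds leave a gap between $r^{1-\epsilon}$ and $r$,
and it would be interesting to know whether $r/\mathrm{polylog}(r)$ is hard to
achieve. The matrices of Theorem~\ref{thm:system} have entries in $\{0,\pm1\}$,
but Lemma~\ref{lem:compress} introduces numbers with polynomially many digits, and
we do not know whether Theorem~\ref{thm:right} holds for matrices with small
integer entries. Finally, our results concern the number of nonzeros. They do not
decide whether the 1-norm ratios of \cite{XFLP} can be improved by a power of $r$
for solutions with exactly $r$ nonzero rows.

\end{document}
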